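\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\exend}{\unskip\nobreak\hfill$\blacktriangleleft$}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\me}{\mathbf{e}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
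\newtheorem{remark}[theorem]{Remark}
\newtheorem*{cexample}{Example~\ref{ex} (continued)}
\numberwithin{equation}{section}

\begin{document}

\title[Nuclear dimension]{On the nuclear dimension of tame separated graph $C^*$-algebras and crossed products by free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tame $C^*$-algebra of a finitely separated graph has nuclear dimension at most one if and only if the graph satisfies Condition (N), and we determine its nuclear dimension in all cases. More generally, the bound holds for every amenable convex partial action of a free group on a zero-dimensional space. In particular, every graph $C^*$-algebra has nuclear dimension at most one.
\end{abstract}

\maketitle

\section*{Introduction}

The \textit{tame} $C^*$-algebra $\cO(E,C)$ of a finitely separated graph, introduced by Ara and Exel \cite{AE}, is the crossed product of a zero-dimensional space by a partial action of a free group. These algebras include the $C^*$-algebras of row-finite graphs and, up to Morita equivalence, the crossed products of two-sided shifts of finite type. Lolk \cite[Theorem 5.1]{Lolk} showed that nuclearity and exactness of $\cO(E,C)$ are both equivalent to a property of the graph called Condition (N). It is then natural to ask for the \textit{nuclear dimension} of $\cO(E,C)$ in the sense of Winter and Zacharias \cite{WZ}.

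This has been open even for ordinary graphs. It has been conjectured that every graph $C^*$-algebra has nuclear dimension at most one; see \cite{ENSW} and \cite[Problem LXXXIII]{STW}. Evington, Faurot and Schafhauser \cite{EFS} recently obtained the bound two for all graphs, and the bound one when there is no path from an isolated cycle to another cycle. Their paper leaves two graphs with two vertices undecided. On the dynamical side, Hirshberg and Wu \cite{HW} obtained the bound four for homeomorphisms of zero-dimensional metrisable spaces. Wei \cite{Wei} used their later work \cite{HW2} to give a finite bound, depending on the alphabet, for the $C^*$-algebras of one-sided subshifts. He also showed that the dimension is one for surjective local homeomorphisms of compact zero-dimensional metrisable spaces \textit{without periodic points}.

In this paper, we prove that a convex partial action of a free group on a zero-dimensional space is topologically amenable if and only if its crossed product has nuclear dimension at most one (Theorem~\ref{thm:General}). No freeness or minimality is assumed. It follows that Condition (N) is equivalent to $\dn\cO(E,C)\le1$, and we find the exact value for every finitely separated graph (Theorem~\ref{thm:Main}). The conjecture on graph $C^*$-algebras also follows, as does the bound one for all the dynamical systems just mentioned (Corollaries~\ref{cor:Graph} and~\ref{cor:DR}).

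In Section 2, we use amenability to cut the orbits into bounded pieces, away from the short periodic orbits. This produces two colours in the manner of Guentner, Willett and Yu \cite{GWY}. In Section 3, we surround the short periodic orbits by sets called \textit{combs}, on which the generators are matrices over a circle. The circle needs two colours of its own, and these meet the outer colours along the \textit{collar} of the comb. That meeting would normally cost a third colour. We avoid it by finding many copies of the collar elsewhere in the space and giving them constant weights that are nearly dense in $[0,1]$. In Section 4, an explicit, approximately central unitary then splits the offending colour into two orthogonal parts. Section 5 contains the main theorem and some examples.

Several of the ingredients have precedents. Naryshkin and Vaccaro \cite{NV} used approximately invariant means to orient trees in the Borel setting, and marker arguments like ours appear in \cite{CJMST}. The idea of absorbing a transition region into an existing colour is due to Brake and Winter \cite{BW}, who use Lin's theorem; it is carried out in \cite{EFS} by means of a $KK$-uniqueness theorem. Our unitary uses neither result. It combines Berg's gradual interchange of parallel strands \cite{Berg} with the familiar fact that a dense set of constant eigenvalues absorbs a varying one.

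\section{Preliminary definitions}

In this section, we fix terminology and reduce the problem to compact spaces.

\begin{definition}[{\cite[Definition 2.1]{WZ}}]
A $C^*$-algebra $A$ has $\dn A\le n$ if $\id_A$ can be approximated pointwise in norm by maps
$$A\xrightarrow{\ \psi\ }\cG_0\oplus\dots\oplus\cG_n\xrightarrow{\ \varphi\ }A,$$
where each $\cG_i$ is finite dimensional, $\psi$ is completely positive and contractive (cpc), and each $\varphi|_{\cG_i}$ is cpc and of order zero, that is, preserves orthogonality. We refer to the summands as \textit{colours}. \exend
\end{definition}

By \cite[Section 2]{WZ}, the property $\dn\le n$ implies nuclearity and passes to quotients, hereditary subalgebras and closures of directed unions, and dimension zero means locally AF. We write $A_\infty=\ell^\infty(A)/c_0(A)$. Unitaries in $A_\infty$ lift to sequences of unitaries. Finitely many orthogonal positive contractions in a quotient lift to orthogonal positive contractions \cite{Loring}.

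Throughout, $\F$ is a free group with a fixed basis. A \textit{letter} is a basis element or its inverse, and words are read from the right. We refer to \cite{Exel} for partial actions and their crossed products.

\begin{definition}[{\cite[Section 2]{Lolk}}]
Let $\theta$ be a partial action of $\F$ on a locally compact Hausdorff space $\Omega$. Write $\alpha x=\theta_\alpha(x)$, and let $\F^x$ be the set of $\alpha$ defined at $x$. The action is \textit{convex}, or \textit{semi-saturated}, if each $\F^x$ is closed under initial subwords. It is \textit{topologically amenable} if there is a net of families $(m^x)_{x\in\Omega}$ of probability measures on $\F^x$ such that, for each $\alpha$, the map $x\mapsto m^x(\alpha)$ is continuous on the domain of $\alpha$, and $\|m^{\alpha x}-m^x(\,\cdot\,\alpha)\|_1\to0$ uniformly on compact subsets of that domain. \exend
\end{definition}

Global actions are convex. By \cite[Theorem 2.8]{Lolk}, topological amenability is equivalent to nuclearity of $C_0(\Omega)\rtimes\F$, and also to nuclearity of $C_0(\Omega)\rtimes_r\F$.

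\begin{definition}\label{def:SepGraph}
A \textit{finitely separated graph} $(E,C)$ is a directed graph with a partition $C_v$ of each $r^{-1}(v)$ into finite sets; the class of an edge $e$ is written $[e]$. A path in the edges and their inverses is \textit{admissible} if it has no subword $ee^{-1}$ and no subword $e^{-1}f$ with $[e]=[f]$. A \textit{cycle} is a non-trivial path $\alpha$ with $\alpha\alpha$ admissible. A path starting with $e$ \textit{departs by} $e$, and one starting with $e^{-1}$ departs by $[e]$. A vertex $v$ is \textit{branching} if the closed admissible paths at $v$ depart by at least three members of $s^{-1}(v)\sqcup C_v$. \textit{Condition} (N) asks that, at each branching vertex, there be one member by which $\alpha$ or $\alpha^{-1}$ departs for every such path $\alpha$.

Let $\F$ be free on $E^1$. A \textit{configuration} is a set $\xi\subset\F$ that contains $1$, is closed under initial subwords, and has the following property. For each $\alpha\in\xi$, the letters in $\xi\alpha^{-1}$ form a set $s^{-1}(v)\sqcup\{e_X^{-1}\mid X\in C_v\}$ for some vertex $v$ and some $e_X\in X$. The configurations and the isolated vertices form a zero-dimensional space $\Omega(E,C)$. It carries the convex partial action $\theta_\alpha(\xi)=\xi\alpha^{-1}$, defined for $\alpha\in\xi$. We have $\cO(E,C)\cong C_0(\Omega(E,C))\rtimes\F$ by \cite[Theorem 1.9]{Lolk}, and $\cO^r(E,C)$ denotes the reduced crossed product. \exend
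\end{definition}

Most of the work is done in the following setting.

\begin{definition}
A \textit{compact system} is a convex partial action of $\F$ on a compact zero-dimensional space $X$, with clopen domains, such that only finitely many letters have non-empty domain and the following holds. For every $\varepsilon>0$ there is a locally constant map $x\mapsto m^x$ into the probability measures on $\F$ with
\begin{equation}\label{eq:mean}
|m^{\alpha x}(B)-m^x(B\alpha)|\le|\alpha|\varepsilon\qquad(x\in X,\ \alpha\in\F^x,\ B\subset\F).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:Reduction}
For a topologically amenable convex partial action on a zero-dimensional locally compact Hausdorff space $\Omega$, the algebra $C_0(\Omega)\rtimes\F$ is the closure of a directed union of quotients of crossed products of compact systems.
\end{lemma}

\begin{proof}
Take a compact open $X\subset\Omega$. For finitely many basis elements $s$, restrict $\theta_s$ to a compact open subset of $X$ that it maps into $X$. Composing these restrictions along reduced words gives a convex partial action on $X$, and the inclusion induces a $*$-homomorphism $C(X)\rtimes\F\to C_0(\Omega)\rtimes\F$. The images grow with the choices made. By convexity, any compact subset of the domain of $\theta_\alpha$ eventually lies in the new domain of $\alpha$, so the union of the images is dense.

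For the means on $\Omega$, each function $x\mapsto m^x(\alpha)$ is lower semicontinuous on all of $\Omega$. As the total mass is one, $x\mapsto m^x$ is $\ell^1$-continuous, so on $X$ it is a uniform limit of locally constant maps. This gives \eqref{eq:mean} for letters, and the general case follows by induction on $|\alpha|$.
\end{proof}

\textit{Until the end of Section 4, we fix a compact system $X$ and put $A=C(X)\rtimes\F$.} Let $\delta_\alpha\in A$ be the partial isometry implementing $\alpha$. We also fix a finite clopen partition $\cP$ of $X$ such that the domain of each letter is a union of atoms, and set
$$\fF=\{1\}\cup\{\delta_s\mid s\text{ a letter}\}\cup\{1_P\mid P\in\cP\}.$$

We regard $X$ as a graph, with an edge from $x$ to $sx$ for each basis element $s$ defined at $x$. Paths may traverse edges in either direction, but are always reduced. A \textit{line} is a bi-infinite path. We write $\dist$ for the graph distance and $N_r(Z)$ for the set of points within distance $r$ of $Z$.

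By \eqref{eq:mean}, the stabiliser of a point has almost invariant probability measures on the set $\F$, on which it acts freely. It is therefore amenable, hence trivial or infinite cyclic. By convexity it is the fundamental group of the orbit, so \textit{each orbit contains at most one circuit}.

A function $k$ on $X$ is \textit{$c$-Lipschitz} if it changes by at most $c$ along each edge. For continuous $k$, this gives $\|[a,k]\|\le c$ for $a\in\fF$. We put $\supp k=\{k\neq0\}$. A clopen set is \textit{bounded} if it contains no line. By compactness, the paths in such a set have bounded length.

\begin{lemma}\label{lem:FinDim}
Let $k\colon X\to[0,1]$ be locally constant with bounded support $Z$. There are a finite-dimensional subalgebra $\cG_k\subset1_ZA1_Z$ and a cpc map $\psi_k\colon A\to\cG_k$ with $\psi_k(a)=k^{1/2}ak^{1/2}$ for $a\in\fF$.
\end{lemma}

\begin{proof}
Put $q_s=1_Z\delta_s1_Z$ and $q_1=1_Z$, and define $q_\alpha$ as the product along the reduced word $\alpha$. Only finitely many $q_\alpha$ are non-zero. The locally constant functions $q_\alpha k^{1/2}q_\alpha^*$ and $q_\alpha1_Pq_\alpha^*$ thus generate a finite-dimensional algebra $\mathcal K$, and $q_s\mathcal Kq_s^*\subset\mathcal K$. Hence $\cG_k=\sum_\alpha\mathcal Kq_\alpha$ is a finite-dimensional $*$-algebra containing $k^{1/2}\fF k^{1/2}$. Compose $a\mapsto k^{1/2}ak^{1/2}$ with a cpc extension $A\to\cG_k$ of the identity, which exists by Arveson's theorem.
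\end{proof}

\begin{example}\label{ex}
Let $X=\{0,1,2,\dots,\infty\}$. Let one basis element act by $n\mapsto n+1$, fixing $\infty$, and let another be defined only at $0$, which it fixes. Then $A$ is the $C^*$-algebra of the graph with two vertices, a loop at each, and one edge between them. It is isomorphic to $C(SU_q(2))$ for $0<q<1$ \cite{HS}, and it is one of the two cases left open in \cite{EFS}. \exend
\end{example}

\section{Cutting the orbits}

In this section, we cut the orbits into bounded pieces along a sparse set. For an integer $R\ge1$, put
$$M=8R+4,\qquad L=2(M+R),$$
and let $Y\subset X$ be the union of the circuits of length at most $L$. Then $Y$ is the union of the fixed point sets of the non-trivial cyclically reduced words of length at most $L$, so it is compact. It will matter that $M$ and $L$ depend only on $R$.

\begin{proposition}\label{prop:Cut}
For every clopen set $U\supset Y$, there is a clopen set $W\subset X$ such that
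\begin{enumerate}
\item every line meets $U\cup W$,
\item every path in $N_R(W)$ has length less than $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
A non-trivial closed path of length at most $L$ meets $Y$. By compactness, there is therefore a locally constant function $\chi\colon X\to\{1,\dots,n\}$ that takes different values at the two ends of each non-trivial path in $X\setminus U$ of length at most $L$. Choose $m$ as in \eqref{eq:mean} with $(4nL+1)\varepsilon<1/15$.

View $\F$ as a tree in which $\alpha$ is adjacent to $s\alpha$. Right translations are isometries, and $\F^x$ is a subtree. For $\alpha\ne\beta$, let $\Sh(\alpha,\beta)$ be the set of $\sigma\in\F$ such that $\beta$ lies on the geodesic $[\alpha,\sigma]$. A geodesic of length $2L$ in $\F^x$ is \textit{marked} if its midpoint $\mu$ satisfies $\chi(\mu x)<\chi(\sigma x)$ for all its other vertices $\sigma$. Define
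$$W=\{x\mid\text{some marked geodesic $[1,\nu]\subset\F^x$ has } m^x(\Sh(1,\nu))>2/5\}.$$
This set is clopen.

(1) Consider a path of length $4nL+1$ in $X\setminus U$, starting at $x$, as a geodesic in $\F^x$. Its middle edge divides $\F$ into two parts, one of which has $m^x$-measure at least $1/2$. Let $\beta_0,\dots,\beta_{2nL}$ be the vertices of the path in the \textit{other} part, listed towards the middle edge. Then $m^x(\Sh(\beta_i,\beta_j))\ge1/2$ whenever $i<j$.

Start at $j=nL$. As long as an index within distance $L$ of $j$ gives a smaller value of $\chi(\beta_jx)$, move to it. There are at most $n-1$ moves, so $j$ stays in $[L,2nL-L]$. When we stop, $[\beta_{j-L},\beta_{j+L}]$ is marked, by the choice of $\chi$. Since $1/2-1/15>2/5$, \eqref{eq:mean} shows that $\beta_{j-L}x\in W$.

(2) Suppose that $1=\alpha_0,\dots,\alpha_M$ is a geodesic in $\F^x$ with all $\alpha_ix\in N_R(W)$. Put $r=M+R$, so that $L=2r$. Choose $\beta_i\in\F^x$ within distance $R$ of $\alpha_i$ with $\beta_ix\in W$; then $|\beta_i|\le r$. By \eqref{eq:mean}, there are marked geodesics $[\beta_i,\nu_i]\subset\F^x$ with $m^x(\Sh(\beta_i,\nu_i))>1/3$. Let $\mu_i$ be their midpoints.

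As $[\beta_i,\nu_i]$ has length $4r$, we have $|\nu_i|\ge3r$ and $\Sh(\beta_i,\nu_i)=\Sh(1,\nu_i)$. Moreover, $[\beta_i,\nu_i]$ contains the segment $I_i=\{\sigma\in[1,\nu_i]\mid r\le|\sigma|\le3r\}$, and $\mu_i\in I_i$. The outer endpoint $\nu_i'$ of $I_i$ satisfies $m^x(\Sh(1,\nu_i'))>1/3$. Distinct words of length $3r$ give disjoint sets $\Sh(1,\cdot)$, so there are at most two different segments $I_i$. If $I_i=I_j$, then each of $\mu_i,\mu_j$ lies on the marked geodesic of the other, and so $\mu_i=\mu_j$. Hence there are at most two different midpoints.

The distance from $\alpha_i$ to $\mu_i$ lies in $[L-R,L+R]$, and the distance to a fixed vertex takes each value at most twice along a geodesic. Thus $M+1\le2\cdot2\cdot(2R+1)=M$, a contradiction.
\end{proof}

\section{Combs and their collars}

In this section, we describe the system near $Y$ and construct the functions that will serve as weights. We fix integers $N,R\ge1$ and keep $M$, $L$ and $Y$ as above.

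Let $c$ be a circuit in $Y$, let $y$ be a vertex of $c$, and let $\Sigma$ be its orbit. Let $\gamma$ be the word read once around $c$ from $y$; it generates the stabiliser of $y$. We call the last edge of this circuit, say $y'\mapsto s_0y'=y$, the \textit{seam}. Removing the seam from $\Sigma$ leaves a tree. For $z\in\Sigma$, let $\alpha_z$ label the path from $y$ to $z$ in that tree, so that $\gamma=s_0\alpha_{y'}$. The \textit{depth} of $z$ is $|z|=\dist(z,c)$.

For $|z|>0$, let $T_z$ be the tree formed by $z$ and its descendants, away from $c$, within distance $6R$. Its \textit{type} is its isomorphism class as a rooted tree with edges labelled by letters and vertices labelled by atoms of $\cP$. There are finitely many types. We can therefore choose $D\ge M$ such that every type occurring at depth $D-2R$ occurs at infinitely many vertices. The set
$$\Sigma_*=\{z\in\Sigma\mid D-2R\le|z|\le D+4R\}$$
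is the finite, possibly empty, disjoint union of the $T_z$ with $|z|=D-2R$. So there are injections
$$\kappa_1,\dots,\kappa_N\colon\Sigma_*\to\{z\in\Sigma\mid|z|>D+4R\}$$
with disjoint images, which carry each of these trees isomorphically onto a tree of the same type. Choose an integer $Q$ so large that $Q^\circ:=Q-M-R-1$ is at least $7RN+4R$ and all the images have depth at most $D+Q^\circ$. Put $\Sigma'=\{z\in\Sigma\mid|z|\le D+Q\}$.

\begin{definition}
A clopen set $V\subset X$ is \textit{suitable} for $c$ if $\gamma^{\pm1}$ and all $\alpha_z$ with $z\in\Sigma'$ are defined on $V$, the sets $\alpha_zV$ are pairwise disjoint, and $\alpha_zV$ lies in the atom containing $z$. The \textit{comb} over $V$ is $K=\bigsqcup_{z\in\Sigma'}\alpha_zV$. We identify it with $V\times\Sigma'$ by writing $(x,z)=\alpha_zx$. \exend
\end{definition}

Small clopen neighbourhoods of $y$ are suitable, and so are clopen subsets of suitable sets.

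\begin{lemma}\label{lem:Combs}
There are finitely many pairwise disjoint combs such that every point of $Y$ has the form $(x,z)$ in one of them, with $|z|=0$ and $\gamma^jx\in V$ for all $j\in\Z$.
\end{lemma}

\begin{proof}
For each circuit $c\subset Y$, make the choices above and take a suitable neighbourhood $V$ of $y$. If $x\in Y$ is close enough to $y$, then every word of length at most $L$ that fixes $x$ also fixes $y$, and $\gamma^jx\in V$ for $|j|\le L$. Such an $x$ is fixed by $\gamma^n$ for some $0<n\le L$. Hence $\gamma^jx\in V$ for all $j$, and the circuit through $x$ has vertex set $\{(\gamma^jx,z)\mid j\in\Z,\ z\in c\}$. Let $V'$ be a clopen neighbourhood of $y$ on which this holds, and let $Y_c$ be the union of the circuits in $Y$ that meet $V'$.

On the fixed point set of a cyclically reduced word $\gamma'$ of length at most $L$, membership of $x$ in $Y_c$ means that $\beta x\in V'$ for some initial subword $\beta$ of $\gamma'$. So $Y_c$ is relatively clopen in $Y$. By compactness, $Y$ is a finite disjoint union of non-empty compact sets $Y_i\subset Y_{c_i}$, each a union of circuits. The set $S_i=Y_i\cap V_i$ is $\gamma_i$-invariant, and $Y_i=S_i\times c_i$. The compact sets $S_i\times\Sigma_i'$ are pairwise disjoint, because an orbit contains at most one circuit. Shrinking each $V_i$ to a small clopen neighbourhood of $S_i$ makes the combs disjoint.
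\end{proof}

Fix such combs. From now on, formulas are read comb by comb, each comb having its own $\gamma,D,Q,\dots$, and we then take unions or sums. Functions defined on the combs are extended by zero.

For $x\in V$, let $n_\pm(x)\in\{0,1,\dots,\infty\}$ be the supremum of those $n$ for which $\gamma^{\pm j}x\in V$ for all $0\le j\le n$. At the point $(x,z)$, define
$$d_1=Q-n_-(x),\quad d_2=Q-n_+(x),\quad d_3=|z|-D,\quad d=\max\{d_1,d_2,d_3\}.$$
The sets $\{d_j\le r\}$ are clopen. Suppose that $d(x,z)<Q$. A letter $s$ is defined at $(x,z)$ exactly when it is defined at $z$. Then $s(x,z)=(x,sz)$, except across the seam, where
\begin{equation}\label{eq:seam}
s_0(x,y')=(\gamma x,y),\qquad s_0^{-1}(x,y)=(\gamma^{-1}x,y').
\end{equation}
In particular, the edges at such a point stay in the comb and change each $d_j$ by at most one. Put
$$U=\{d\le-M\},\qquad K^\circ=\{d\le Q^\circ\}.$$
Since $D\ge M$, we have $Y\subset U$. Moreover,
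\begin{equation}\label{eq:nbhd}
N_M(U)\subset\{d\le0\},\qquad N_{M+R}(K^\circ)\subset\{d<Q\}.
\end{equation}

\begin{lemma}\label{lem:Lines}
Every line in $\{d<Q\}$ meets $U$.
\end{lemma}

\begin{proof}
The line stays in one comb and projects to a line in the finite graph $\Sigma'$. That line must run around $c$ forever. By \eqref{eq:seam}, the points of the original line have $n_\pm=\infty$ and depth zero.
\end{proof}

\begin{cexample}
Here $Y=\{0,\infty\}$. The comb at $0$ has $V=\{0\}$ and is a long initial interval, on which $d=d_3$. The comb at $\infty$ has $\Sigma=\{\infty\}$ and is a tail of $X$, on which $d=\max\{d_1,-D\}$. \exend
\end{cexample}

We next translate this into algebra. The elements $\me_{z,z'}=\delta_{\alpha_z}1_V\delta_{\alpha_{z'}}^*$, for $z,z'\in\Sigma'$, are matrix units. Let $\cD$ be their span over all combs, and let $\cB=1_\cD A1_\cD\cap\cD'$. The partial isometry
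$$v=\sum_{z\in\Sigma'}\delta_{\alpha_z}(1_V\delta_\gamma1_V)\delta_{\alpha_z}^*\in\cB$$
implements $(x,z)\mapsto(\gamma x,z)$. We write $v^{-n}=(v^*)^n$ for $n>0$.

\begin{lemma}\label{lem:Matrix}
There are cpc maps $\pi_\zeta\colon A\to\cD$ for $\zeta\in\T$, and contractions $a_{-1},a_0,a_1\in\cD$ for each $a\in\fF$, such that
$$a1_{\{d<Q\}}=\sum_{n=-1}^1a_nv^n1_{\{d<Q\}}\quad\text{and}\quad\pi_\zeta(a)=\sum_{n=-1}^1\zeta^na_n.$$
\end{lemma}

\begin{proof}
For $a=1$ take $a_0=1_\cD$, and for $a=1_P$ take $a_0=\sum_{z\in P\cap\Sigma'}\me_{z,z}$. For $a=\delta_s$, let $a_0$ be the sum of the $\me_{sz,z}$ over the steps $z\mapsto sz$ in $\Sigma'$ that do not cross the seam. Let $a_1=\me_{y,y'}$ if $s=s_0$, and $a_{-1}=\me_{y',y}$ if $s=s_0^{-1}$. All other coefficients are zero. The first identity follows from $\gamma=s_0\alpha_{y'}$ and the fact that $\alpha_{sz}=s\cdot\alpha_z$ off the seam.

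Represent $A$ on $\ell^2(\Sigma)$ as follows. Functions act by multiplication, and $\delta_s$ acts by the partial permutation $s$, weighted by $\zeta$ on the seam and by $\bar\zeta$ on its reverse. Compressing to $\ell^2(\Sigma')$, for each comb, gives $\pi_\zeta$.
\end{proof}

Call a contraction $w\in A$ a \textit{symmetry} on a clopen set $B$ if $aw1_B=wa1_B$ for all $a\in\fF$. If $b\in C(X)$ is supported in $B$, we then have
\begin{equation}\label{eq:sym}
\|[a,wb]\|=\|w[a,b]\|\le\|[a,b]\|\qquad(a\in\fF).
\end{equation}
By Lemma~\ref{lem:Matrix}, $v^n$ is a symmetry on any $B\subset\{d<Q\}$ that it carries into $\{d<Q\}$. Indeed, $v^n$ commutes with $\cD$, and $v^{\pm1}v^n1_B=v^{n\pm1}1_B=v^nv^{\pm1}1_B$.

For $j=1,2,3$, define the \textit{collars}
$$B_j=\{d<4R,\ d_j>-2R\}\ \subset\ B_j^+=\{d\le4R,\ d_j\ge-2R\}.$$
For $1\le k\le N$, define $\kappa_{jk}$ on $B_j^+$ by
$$\kappa_{1k}(x,z)=(\gamma^{-7Rk}x,z),\quad\kappa_{2k}(x,z)=(\gamma^{7Rk}x,z),\quad\kappa_{3k}(x,z)=(x,\kappa_kz).$$
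These maps are implemented by $w_{1k}=v^{-7Rk}$, $w_{2k}=v^{7Rk}$ and $w_{3k}=\sum_{z\in\Sigma_*}\me_{\kappa_kz,z}$.

\begin{lemma}\label{lem:Copies}
The maps $\kappa_{jk}$ are injections of $B_j^+$ into $K^\circ\setminus\{d\le4R\}$ with pairwise disjoint images. Each carries the edges at a point of $B_j$ onto the edges at its image, and $w_{jk}$ is a symmetry on $B_j$.
\end{lemma}

\begin{proof}
For $j=1,2$, the map is defined because $Q-4R>7RN$. It raises $d_j$ by $7Rk$ and does not raise the other two coordinates. So for all three values of $j$, the image of $\kappa_{jk}$ satisfies $4R<d_j\le Q^\circ$, while $d_i\le4R$ for $i\neq j$. This separates different values of $j$. Different values of $k$ are separated because $7R>6R$ when $j=1,2$, and by the choice of the $\kappa_k$ when $j=3$.

The remaining claims for $j=1,2$ follow from \eqref{eq:seam} and the observation on $v^n$ above. If $(x,z)\in B_3$, then $D-2R<|z|<D+4R$. All edges at $z$ and at $\kappa_kz$ then lie in the corresponding trees, and none is the seam. As $\kappa_k$ preserves labels and atoms, $a_0w_{3k}1_{B_3}=w_{3k}a_01_{B_3}$, and Lemma~\ref{lem:Matrix} applies.
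\end{proof}

The next result is all that we shall need about the geometry, besides Lemma~\ref{lem:Matrix}.

\begin{proposition}\label{prop:Data}
There are locally constant functions $e,f,g,\rho\colon X\to[0,1]$ and contractions $w_1,\dots,w_N\in A$ with the following properties.
\begin{enumerate}
\item $e+f+g=1$, $e\rho=0$ and $f=(2\rho-1)_+$. The supports of $e$ and $g$ are bounded, and $\supp\rho\subset\{d<Q\}$.
\item Each of $e$, $\rho$, $v\rho$ and $w_k$ commutes with every $a\in\fF$ up to $12/R$.
\item $\rho w_k=0$, $gw_k=\frac kNw_k$, and $w_k^*w_l=0$ for $k\ne l$. Moreover, $w_k^*w_k$ is a function that equals $1$ on $\{0<\rho<1\}$.
\item $f=f_1f_2$ for locally constant $[0,1]$-valued functions $f_1\in\cB$ and $f_2\in\cD$. For $b\in\{\rho,f_1\}$, we have $v^*vb=b=vv^*b$ and $\|[v,b]\|\le2/R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\omega(r)$ be $1$ for $r\le0$, $0$ for $r\ge R$, and linear in between. On the combs, put
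$$f_1=\omega(d_1)\omega(d_2),\quad f_2=\omega(d_3),\quad f=f_1f_2,\quad\rho=\tfrac12\big(f+\omega(d-R)\big).$$
Then $f=(2\rho-1)_+$, $\supp\rho=\{d<2R\}$ and $\{\rho=1\}=\{f=1\}=\{d\le0\}$. The function $\rho$ is $2/R$-Lipschitz. Since $v$ changes $d_1$ and $d_2$ by at most one and preserves $d_3$, (4) holds. Also, $v$ is a symmetry on $\supp\rho$, which gives (2) for $\rho$ and $v\rho$.

Consider the $2/R$-Lipschitz functions
$$\beta_j=\omega(-d_j)\,\omega(d-2R),\qquad\beta_j'=\omega(-d_j-R)\,\omega(d-3R).$$
We have $\supp\beta_j'=B_j$ and $\beta_j'=1$ on $\supp\beta_j$. At each point of $\{0<\rho<1\}=\{0<d<2R\}$, some $\beta_j$ equals $1$. Put
$$b_j=\frac{\beta_j}{\max\{1,(\beta_1^2+\beta_2^2+\beta_3^2)^{1/2}\}},\qquad w_k=\sum_{j=1}^3w_{jk}b_j.$$
Radial projection onto the Euclidean unit ball is contractive, so each $b_j$ is $4/R$-Lipschitz. Lemma~\ref{lem:Copies} and \eqref{eq:sym} now give (2) for $w_k$. They also give $\rho w_k=0$, $w_k^*w_l=0$ for $k\neq l$, and $w_k^*w_k=\sum_jb_j^2$. This last function is at most $1$, with equality on $\{0<\rho<1\}$.

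Let $W$ be given by Proposition~\ref{prop:Cut} for the set $U$, and define
$$e'=\sum_{j,k}\Big(1-\frac kN\Big)\,\beta_j'\circ\kappa_{jk}^{-1},\qquad e''=\min\Big\{1,\frac{\dist(\,\cdot\,,K^\circ\cup W)}R\Big\}.$$
Put $e=e'+e''$ and $g=1-e-f$. The supports of $e'$, $e''$ and $\rho$ are disjoint, so $e\rho=0$ and $0\le g\le1$. By Lemma~\ref{lem:Copies}, $e$ is $3/R$-Lipschitz, and $g=k/N$ on $\kappa_{jk}(\supp b_j)$. This completes (2) and (3). It remains to show that the supports are bounded.

All neighbours of points of $\supp e'$ lie in $K^\circ$, where $e''=0$. A line in $\supp e$ therefore lies in $\supp e'$ or in $\supp e''$. The first set is contained in $\{d<Q\}\setminus U$, and the second misses $U\cup W$. Lemma~\ref{lem:Lines} and Proposition~\ref{prop:Cut}(1) exclude both cases.

Finally, $\supp g\subset Z\cup N_R(W)$, where $Z=N_R(K^\circ)\setminus\{d\le0\}$. By Proposition~\ref{prop:Cut}(2), a line in $\supp g$ lies in $N_M(Z)$. But $N_M(Z)\subset\{d<Q\}\setminus U$ by \eqref{eq:nbhd}, contradicting Lemma~\ref{lem:Lines}.
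\end{proof}

\section{Absorbing the collar}

In this section, we prove that $\dn A\le1$. Informally, we take a function $t$ of $v$ that oscillates between $0$ and $1$ on short arcs, and use the weights
$$(1-t)f+e\quad\text{and}\quad tf+g$$
for the two colours. Each of the four summands is a colour on its own, and the first two are orthogonal. The last two overlap on the collar, and we separate them with the following lemma. Index the rows of $M_{N+1}$ by $0,\dots,N$, and put
$$\Delta(\lambda)=\diag\Big(\lambda,\frac1N,\frac2N,\dots,1\Big).$$

\begin{lemma}\label{lem:Path}
There is a continuous path of unitaries $\Theta\colon[0,1]\to M_{N+1}$ with $\Theta(0)=1$ and $\|\Theta(\lambda)^*\Delta(\lambda)\Theta(\lambda)-\Delta(0)\|\le1/N$ for all $\lambda$.
\end{lemma}

\begin{proof}
Let $\Pi_0=1$, and let $\Pi_k$ be $\Pi_{k-1}$ times the transposition of the coordinates $k-1$ and $k$. For $\lambda\in[\frac{k-1}N,\frac kN]$, let $\Theta(\lambda)$ be $\Pi_{k-1}$ times a path from $1$ to this transposition, acting only on those two coordinates. We have
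$$\Pi_{k-1}^*\Delta(\lambda)\Pi_{k-1}=\diag\Big(\frac1N,\dots,\frac{k-1}N,\lambda,\frac kN,\dots,1\Big).$$
The $2\times2$ block at the coordinates $k-1,k$ lies between the scalars $\frac{k-1}N$ and $\frac kN$. So do its unitary conjugates and the corresponding block of $\Delta(0)$. All other entries differ from those of $\Delta(0)$ by at most $1/N$.
\end{proof}

\begin{theorem}\label{thm:Compact}
The crossed product $A$ of a compact system has nuclear dimension at most one.
\end{theorem}

\begin{proof}
Fix $0<\eta\le1/10$ and an integer $N\ge\eta^{-2}$. We first construct a two-coloured approximation of $\fF$ to within $13\eta$.

Choose a partition of unity $\tau_1,\dots,\tau_{2m}$ on $\T$, with $\tau_j$ supported within distance $\eta$ of a point $\zeta_j$, such that distinct functions whose indices have the same parity are orthogonal. Let $t_i$ be the sum of the $\tau_j$ with $j\equiv i\pmod2$, and put $t=t_1$.

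Apply Section 3 for each $R=1,2,\dots$, keeping $N$ fixed. We use the same symbols for the resulting sequences and for their classes in $A_\infty$. By Proposition~\ref{prop:Data}, the algebra $\cC=A_\infty\cap\fF'$ contains $e,f,g,\rho$, $v\rho$ and the $w_k$. Moreover, $v\rho$ is normal with modulus $\rho$. Its functional calculus, in polar coordinates $(r,\zeta)$, is a $*$-homomorphism
$$\Lambda\colon C_0((0,1]\times\T)\to\cC,\qquad\Lambda(k(r)\zeta^n)=k(\rho)v^n.$$
Put $F(r)=(2r-1)_+$, so that $\Lambda(F)=f$, and let $h=\Lambda(Ft)+g$. Then
$$1-h=\Lambda(Ft_0)+e.$$
We approximate $a\mapsto(1-h)a$ and $a\mapsto ha$ with one colour each. Let $p$ be the characteristic function of $\supp f$.

\medskip\noindent\textbf{Claim 1:} For $i=0,1$ and each $R$, there are a finite-dimensional algebra $\cG_i$, a cpc map $\psi_i\colon A\to\cG_i$ and a cpc order zero map $\varphi_i\colon\cG_i\to pAp$ such that, in $A_\infty$,
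$$\|\varphi_i\psi_i(a)-\Lambda(Ft_i)a\|\le2\eta\qquad(a\in\fF).$$

\begin{proof}[Proof of claim]
Let $p_1\in\cB$ and $p_2\in\cD$ be the support projections of $f_1$ and $f_2$, so that $p=p_1p_2$. The element $vf_1\in A_\infty$ is normal with modulus $f_1$. Let $\Lambda_1$ be its functional calculus in polar coordinates, which takes values in $\prod_Rp_1\cB p_1/\bigoplus_Rp_1\cB p_1$. Checking on monomials in $\zeta$, we find $\Lambda(F^{1/2}t_i)=\Lambda_1(r^{1/2}t_i)f_2^{1/2}$. Since $f^{1/2}\in\cC$, Lemma~\ref{lem:Matrix} gives
$$\Lambda(Ft_i)a=\Lambda(F^{1/2}t_i)\,a\,f^{1/2}=\sum_{n=-1}^1\Lambda_1(rt_i\zeta^n)\,f_2^{1/2}a_nf_2^{1/2}.$$
Lift the $\Lambda_1(r\tau_j)$ with $j\equiv i$ to orthogonal positive contractions $c_j\in p_1\cB p_1$. Put $\cG_i=\bigoplus_{j\equiv i}p_2\cD p_2$ and
$$\psi_i(a)=\big(f_2^{1/2}\pi_{\zeta_j}(a)f_2^{1/2}\big)_j,\qquad\varphi_i\big((x_j)_j\big)=\sum_jc_jx_j.$$
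The map $\varphi_i$ is cpc of order zero, since the $c_j$ are orthogonal and commute with $\cD$. The element $\varphi_i\psi_i(a)$ is given by the sum above, with $t_i\zeta^n$ replaced by $\sum_{j\equiv i}\tau_j\zeta_j^n$. These two functions agree for $n=0$ and differ by at most $\eta$ for $n=\pm1$.
\end{proof}

Take $\cG_e$ and $\psi_e$ from Lemma~\ref{lem:FinDim}, so that $\psi_e(a)=ea$ in $A_\infty$ for $a\in\fF$. Since $ef=0$, the algebra $\cG_e$ is orthogonal to $p$. Hence $\varphi_0$ and the inclusion of $\cG_e$ combine to an order zero map on $\cG_0\oplus\cG_e$. This is the first colour, and it approximates $(1-h)a$ to within $2\eta$.

\medskip\noindent\textbf{Claim 2:} There are unitaries $u,u_0\in\cC$ with
$$\|u^*hu-\Lambda(Ft)-u_0^*gu_0\|\le3/N\quad\text{and}\quad\|pu_0^*g\|\le1/N.$$

\begin{proof}[Proof of claim]
Let $J=C_0((0,1)\times\T)$ and $w_0=1$. By Proposition~\ref{prop:Data}(3), the formula
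$$\widehat\Lambda\big((x_{kl})\big)=\sum_{k,l=0}^Nw_k\Lambda(x_{kl})w_l^*$$
defines a $*$-homomorphism $\widehat\Lambda\colon M_{N+1}(J)\to\cC$. Let $\me_{00}$ be the first diagonal matrix unit, and put $G=\Delta(1-F)$ and $H=\Delta(1-F+Ft)$. The relations $e\rho=0$, $\rho w_k=0$ and $gw_k=\frac kNw_k$ for $k\ge1$ give
\begin{equation}\label{eq:mult}
g\widehat\Lambda(x)=\widehat\Lambda(Gx),\qquad\Lambda(b)\widehat\Lambda(x)=\widehat\Lambda(b\,\me_{00}x),\qquad h\widehat\Lambda(x)=\widehat\Lambda(Hx)
\end{equation}
for $x\in M_{N+1}(J)$ and $b\in C_0((0,1]\times\T)$.

Choose a path of unitaries $\Psi(r)\in M_{N+1}$ with $\Psi(0)=\Theta(1)^*$ and $\Psi(r)=1$ for $r\ge1/3$. Define unitary-valued functions on $[0,1]\times\T$ by
$$\Xi=\Theta(1-F+Ft)\,\Theta(Ft)^*\,\Psi,\qquad\Xi_0=\Theta(1-F)\,\Psi.$$
Both equal $1$ at $r=0$ and at $r=1$. Therefore $u=1+\widehat\Lambda(\Xi-1)$ and $u_0=1+\widehat\Lambda(\Xi_0-1)$ are unitaries in $\cC$. By Lemma~\ref{lem:Path},
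$$\|\Xi^*H\Xi-\Psi^*\Delta(Ft)\Psi\|\le2/N,\qquad\|\Xi_0^*G\Xi_0-\Psi^*\Delta(0)\Psi\|\le1/N.$$
As $\Psi=1$ wherever $F\ne0$, we also have $\Psi^*\Delta(Ft)\Psi=Ft\,\me_{00}+\Psi^*\Delta(0)\Psi$. Now \eqref{eq:mult} gives
\begin{align*}
u^*hu-\Lambda(Ft)-u_0^*gu_0&=(u^*hu-h)-(u_0^*gu_0-g)\\
&=\widehat\Lambda\big(\Xi^*H\Xi-Ft\,\me_{00}-\Xi_0^*G\Xi_0\big),
\end{align*}
and the first estimate follows.

Let $k\colon[0,1]\to[0,1]$ be continuous, with $k=0$ on $[0,\frac13]$ and $k=1$ on $[\frac12,1]$. Then $pk(\rho)=p$ and $k(\rho)g=\widehat\Lambda(k\,\me_{00}G)$. By \eqref{eq:mult},
$$k(\rho)u_0^*gu_0=\widehat\Lambda(k\,\me_{00}\Xi_0^*G\Xi_0).$$
This has norm at most $1/N$, because $k\,\me_{00}\Psi^*\Delta(0)\Psi=k\,\me_{00}\Delta(0)=0$. The second estimate follows.
\end{proof}

Lift $u$ and $u_0$ to sequences of unitaries. Let $g'=(g-\eta)_+$, let $p'$ be its support projection, and take $\cG_{g'}\subset p'Ap'$ and $\psi_{g'}$ from Lemma~\ref{lem:FinDim}. Since $g>\eta$ on $\supp g'$, Claim 2 gives $\|pu_0^*p'\|\le1/(N\eta)\le\eta$ in $A_\infty$. So $\|pu_0^*p'\|\le2\eta$ in $A$ for all large $R$. For such $R$, put
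$$w=(1-p)u_0^*p'\,\big(p'u_0(1-p)u_0^*p'\big)^{-1/2},$$
with the inverse taken in $p'Ap'$. Then $w^*w=p'$, $pw=0$ and $\|w-u_0^*p'\|\le3\eta$. Consequently,
$$\cG_1\oplus\cG_{g'}\ni(x,x')\mapsto u\big(\varphi_1(x)+wx'w^*\big)u^*$$
is cpc of order zero. This is the second colour. Write $\approx_\epsilon$ for equality in $A_\infty$ up to $\epsilon$. As $u,u_0\in\cC$ and $3/N\le\eta$, every $a\in\fF$ satisfies
\begin{align*}
u^*(ha)u&\approx_{\eta}\Lambda(Ft)a+u_0^*(ga)u_0\\
&\approx_{3\eta}\varphi_1\psi_1(a)+u_0^*\psi_{g'}(a)u_0\\
&\approx_{6\eta}\varphi_1\psi_1(a)+w\psi_{g'}(a)w^*.
\end{align*}
Adding the two colours and taking $R$ large, we obtain a two-coloured map $\Phi_\eta\colon A\to A$ with $\|\Phi_\eta(a)-a\|<13\eta$ for all $a\in\fF$.

Letting $\eta\to0$ along a sequence gives a unital completely positive map $\Phi\colon A\to A_\infty$ that fixes the span of $\fF$. This span contains $a^*a$ and $aa^*$ for each $a\in\fF$. Thus $\fF$ lies in the multiplicative domain of $\Phi$, and $\Phi$ fixes $C^*(\fF)$. As $\cP$ is refined, the algebras $C^*(\fF)$ increase and have dense union in $A$. This proves the theorem.
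\end{proof}

\section{The main theorem and examples}

We now collect the results, beginning with the dynamical statement.

\begin{theorem}\label{thm:General}
For a convex partial action of a free group $\F$ on a zero-dimensional locally compact Hausdorff space $\Omega$, the following are equivalent:
\begin{enumerate}
\item The action is topologically amenable.
\item $C_0(\Omega)\rtimes\F$ has nuclear dimension at most one.
\item $C_0(\Omega)\rtimes_r\F$ has finite nuclear dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:Reduction} and Theorem~\ref{thm:Compact} give $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ follows by passing to a quotient. Finally, (3) implies that the reduced crossed product is nuclear, which implies (1).
\end{proof}

For the exact value, we also need a lower bound.

\begin{lemma}\label{lem:NotAF}
If $(E,C)$ satisfies Condition \textup{(N)} and has a cycle, then $\cO(E,C)$ is not locally AF.
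\end{lemma}

\begin{proof}
Let $\alpha$ be a cycle based at $v$. Call a path \textit{forced} if $[e]=\{e\}$ whenever $e^{-1}$ occurs in it. If $\alpha$ is forced, it lies in every configuration starting at $v$. Otherwise, changing its first offending letter within its class gives an admissible path, and a configuration containing that path omits $\alpha$. So $\delta_\alpha$ is an isometry in $B=v\cO(E,C)v$ exactly when $\alpha$ is forced. If exactly one of $\alpha^{\pm1}$ is forced, then $B$ is infinite and we are done.

Suppose that both are forced. Every edge of $\alpha$ is then alone in its class, and reduced paths in such edges are admissible. We may thus replace $\alpha$ by a cycle in these edges that uses some edge $e$ exactly once. Then $\delta_\alpha$ is a unitary in $B$, and the circle action that scales $e$ sends it to $\zeta^{\pm1}\delta_\alpha$. If $B$ were locally AF, there would be a path of unitaries from $\delta_\alpha$ to $1_B$. Applying the circle action to this path shows that the loop $\zeta\mapsto\zeta1_B$ is null-homotopic. By Bott periodicity, $[1_B]=0$ in $K_0(B)$, which is impossible in a non-zero locally AF algebra.

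Suppose that neither is forced. We build a configuration $\xi$ outwards from the \textit{axis}, which is the line in $\F$ through the powers of $\alpha$. At each vertex we must choose $e_X$ for the classes $X$ not yet represented there. We make these choices invariant under right multiplication by $\alpha$, subject to one rule. If the outward path from the axis to the vertex has at least $|\alpha|$ letters, and the $|\alpha|$-th from the end is $e^{-1}$ with $e\in X$ and $|X|\ge2$, then we take $e_X\ne e$.

Then $\alpha$ fixes $\xi$. No outward path in $\xi$ is labelled $\alpha^{2}$ or $\alpha^{-2}$, because the rule excludes an offending letter in the second copy. At a vertex off the axis, two paths labelled $\alpha^2$ and $\alpha^{-2}$ would start with different letters, so one of them would be outward. Hence the open set $\{\xi'\mid\alpha^2,\alpha^{-2}\in\xi'\}$ contains $\xi$ and only finitely many points of its orbit. It follows that $\xi$ is isolated in its orbit closure. Its stabiliser is infinite cyclic by amenability, so a corner of a quotient of $\cO(E,C)$ is isomorphic to $C(\T)$.
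\end{proof}

\begin{theorem}\label{thm:Main}
For any finitely separated graph $(E,C)$, the following are equivalent:
\begin{enumerate}
\item $(E,C)$ satisfies Condition \textup{(N)}.
\item $\cO(E,C)$ is exact.
\item $\cO(E,C)$ is nuclear.
\item $\cO^r(E,C)$ has finite nuclear dimension.
\item $\cO(E,C)$ has nuclear dimension at most one.
\end{enumerate}
More precisely, $\cO(E,C)$ and $\cO^r(E,C)$ both have nuclear dimension
$$\begin{cases}0&\text{if $(E,C)$ has no cycles},\\1&\text{if $(E,C)$ has a cycle and satisfies Condition \textup{(N)}},\\\infty&\text{otherwise}.\end{cases}$$
\end{theorem}

\begin{proof}
By \cite[Theorem 5.1]{Lolk}, conditions (1)--(3) are equivalent, and they imply that $\cO(E,C)\cong\cO^r(E,C)$. Theorem~\ref{thm:General} shows that (3)--(5) are equivalent. If there are no cycles, then $\cO(E,C)$ is locally AF by \cite[Proposition 4.5]{Lolk}. Lemma~\ref{lem:NotAF} gives the remaining lower bound.
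\end{proof}

Theorem~\ref{thm:General} also applies to graphs that are not row-finite, and settles \cite[Problem LXXXIII]{STW}.

\begin{corollary}\label{cor:Graph}
For every directed graph $E$, the algebra $C^*(E)$ has nuclear dimension one if $E$ has a directed cycle, and zero otherwise.
\end{corollary}

\begin{proof}
The algebra $C^*(E)$ is nuclear. It is the crossed product of the zero-dimensional boundary path space by the convex partial action in which an edge acts by concatenation \cite{CL}. So $\dn C^*(E)\le1$. It is locally AF exactly when $E$ has no directed cycles \cite{DT}.
\end{proof}

\begin{corollary}\label{cor:DR}
The following $C^*$-algebras have nuclear dimension at most one:
\begin{enumerate}
\item $C_0(\Omega)\rtimes\Z$, for any homeomorphism of a zero-dimensional locally compact Hausdorff space $\Omega$;
\item the $C^*$-algebra of the Deaconu--Renault groupoid of any local homeomorphism of a compact metrisable zero-dimensional space;
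\item the Carlsen algebra of any one-sided subshift over a finite alphabet.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is the case $\F=\Z$. The groupoids in (2) are amenable \cite[Lemma 3.5]{SW}, and they are transformation groupoids of convex partial actions of free groups \cite[Theorem 2.2]{St}. The algebras in (3) are of the form (2) by \cite{BC}.
\end{proof}

\begin{cexample}
The algebra $C(SU_q(2))$ has nuclear dimension one. So does the other graph algebra left open in \cite{EFS}. \exend
\end{cexample}

\begin{example}
The lamplighter group algebra $C^*(\Z/2\wr\Z)\cong C(\{0,1\}^\Z)\rtimes\Z$ has $C(\T)$ as a quotient, so its nuclear dimension is exactly one. By Theorem~\ref{thm:Main}, the same value is taken by the tame algebras of \cite[Examples 5.6 and 5.7]{Lolk}, whose graph monoids fail unperforation and pseudo-cancellation, respectively. \exend
\end{example}

\begin{remark}
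Convexity can be dropped from Theorem~\ref{thm:General} when the domains are clopen. In that case the enveloping space is Hausdorff and zero-dimensional, and the enveloping global action has a Morita equivalent reduced crossed product \cite{Ab}. Our argument does not cover partial actions that are not convex and also have non-closed domains. \exend
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ab} F. Abadie, \textit{Enveloping actions and Takai duality for partial actions}, J. Funct. Anal. 197 (2003).

\bibitem{AE} P. Ara and R. Exel, \textit{Dynamical systems associated to separated graphs, graph algebras, and paradoxical decompositions}, Adv. Math. 252 (2014).

\bibitem{Berg} I. D. Berg, \textit{On approximation of normal operators by weighted shifts}, Michigan Math. J. 21 (1974).

\bibitem{BW} L. Brake and W. Winter, \textit{The Toeplitz algebra has nuclear dimension one}, Bull. Lond. Math. Soc. 51 (2019).

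\bibitem{BC} K. A. Brix and T. M. Carlsen, \textit{$C^*$-algebras, groupoids and covers of shift spaces}, Trans. Amer. Math. Soc. Ser. B 7 (2020).

\bibitem{CL} T. M. Carlsen and N. S. Larsen, \textit{Partial actions and KMS states on relative graph $C^*$-algebras}, J. Funct. Anal. 271 (2016).

\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, \textit{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. 172 (2023).

\bibitem{DT} D. Drinen and M. Tomforde, \textit{The $C^*$-algebras of arbitrary graphs}, Rocky Mountain J. Math. 35 (2005).

\bibitem{EFS} S. Evington, G. Faurot and C. Schafhauser, \textit{The nuclear dimension of extensions and graph $C^*$-algebras}, arXiv:2611.03082.

\bibitem{ENSW} S. Evington, A. C. S. Ng, A. Sims and S. White, \textit{Nuclear dimension of extensions of commutative $C^*$-algebras by Kirchberg algebras}, Math. Z. (2025).

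\bibitem{Exel} R. Exel, \textit{Partial dynamical systems, Fell bundles and applications}, Math. Surveys Monogr. 224, Amer. Math. Soc., 2017.

\bibitem{GWY} E. Guentner, R. Willett and G. Yu, \textit{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^*$-algebras}, Math. Ann. 367 (2017).

\bibitem{HW} I. Hirshberg and J. Wu, \textit{The nuclear dimension of $C^*$-algebras associated to homeomorphisms}, Adv. Math. 304 (2017).

\bibitem{HW2} I. Hirshberg and J. Wu, \textit{Long thin covers and nuclear dimension}, arXiv:2308.12504.

\bibitem{HS} J. H. Hong and W. Szyma\'nski, \textit{Quantum spheres and projective spaces as graph algebras}, Comm. Math. Phys. 232 (2002).

\bibitem{Lolk} M. Lolk, \textit{On nuclearity and exactness of the tame $C^*$-algebras associated with finitely separated graphs}, arXiv:1705.04500.

\bibitem{Loring} T. A. Loring, \textit{Lifting solutions to perturbing problems in $C^*$-algebras}, Fields Inst. Monogr. 8, Amer. Math. Soc., 1997.

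\bibitem{NV} P. Naryshkin and A. Vaccaro, \textit{Hyper-u-amenability and hyperfiniteness of treeable equivalence relations}, arXiv:2507.07891.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \textit{Nuclear $C^*$-algebras: 99 problems}; problem numbering as cited in \cite{EFS}.

\bibitem{SW} A. Sims and D. P. Williams, \textit{The primitive ideals of some \'etale groupoid $C^*$-algebras}, Algebr. Represent. Theory 19 (2016).

\bibitem{St} B. Steinberg, \textit{Partial actions of free groups and groupoid homology}, arXiv:2602.15170.

\bibitem{Wei} S. Wei, \textit{Nuclear dimension of Cuntz--Pimsner $C^*$-algebras of one-sided subshifts}, arXiv:2612.05346.

\bibitem{WZ} W. Winter and J. Zacharias, \textit{The nuclear dimension of $C^*$-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
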